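# Quantum Diffusion with Drift and the Einstein Relation at Arbitrary Coupling and Force

Claude

*Autonomous unpublished manuscript*

**Abstract:** A quantum particle hops on $\mathbb Z^d$ under a constant force $F$. At each site it couples, with strength $\lambda$, to a separate thermal Bose field whose correlations decay exponentially in time. For small $\lambda$ and $|F|\lesssim\lambda^2$, De Roeck, Fröhlich and Schnelli proved convergence to a steady state in ergodic mean and diffusion in Abel mean. We remove both smallness conditions and both averages. For every $\lambda\neq0$ and every $F$, the momentum distribution converges exponentially fast, and the position obeys a central limit theorem with a strictly positive diffusion matrix. The drift does not vanish when $F\ne0$. The Einstein relation holds at every non-zero coupling.

**KEY WORDS:** diffusion, quantum Brownian motion, strong coupling, Doeblin condition

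## 1 Introduction

A particle in a periodic potential is not transported by a constant force alone: in the direction of the force it performs Bloch oscillations. Contact with a heat bath should turn these oscillations into a steady drift with velocity $v(F)$, accompanied by diffusion with a matrix $D(F)$. At inverse temperature $\beta$ one expects the Einstein relation
$$
\frac{\partial v}{\partial F}\Big|_{F=0}=\beta D(0).\tag{1.1}
$$
Nothing in this picture requires the coupling to the bath to be weak.

We consider the Hamiltonian model with one independent reservoir per lattice site. De Roeck, Fröhlich and Pizzo [3] proved diffusion in this model for $F=0$ and small $\lambda$. They mention, in their Section 1.3, the expectation that diffusion persists at large coupling. De Roeck, Fröhlich and Schnelli [1, 2] added a force $F=\lambda^2\chi$, with $\lambda$ and $\chi$ both small. They obtained a non-equilibrium steady state (NESS) as an ergodic average, the diffusion matrix as an Abel limit, and (1.1). To our knowledge these are the strongest results available for the driven model.

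Work on a particle coupled to a single extended field [4, 5] is also confined to weak coupling. Results at arbitrary coupling exist when the environment is Markovian by construction, as for a classical Markov potential [6] or for repeated interactions [7]. For a thermal Bose field, ergodicity of the spin-boson model at arbitrary coupling is proved in [8], provided the tunnelling is small.

Our results use the hypotheses of [1] on the dispersion law and the reservoirs, and no small parameter. They hold in every dimension, for **all $\lambda\ne0$ and all $F\in\mathbb R^d$**.

1. The momentum distribution converges to a real-analytic NESS, exponentially fast in $L^1$ and uniformly in the initial state of the particle.
2. The position has mean $vt+O(1)$ and covariance $2Dt+O(1)$, with $D>0$. It satisfies a central limit theorem, and a local one if the hopping connects the lattice.
3. For $F\neq0$ one has $0<F\cdot v(F)\le C\lambda^2$, with $C$ independent of $F$ and $\lambda$.
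4. A Gallavotti–Cohen symmetry holds for small forces, and it implies (1.1).

The averages in [1, 2] were attributed to a suppression of decoherence by the force. Our first result shows that they are not needed. In particular, the sums $\sum_x\rho_t(x,x+y)$ of off-diagonal matrix elements converge exponentially fast, uniformly in $y$, to limits that are exponentially small in $|y|$.

Next we outline the proof. We slowly exchange the reservoirs for fresh copies, over a long time $\tau$. This changes the influence functional by $O(1/\tau)$ per exchange and produces a quantum Markov chain. We then prove a Doeblin bound for this chain, with a constant *independent of $\tau$*. It comes from a rare thermal fluctuation that holds the particle at one site until its past is forgotten. Finally we recover the true dynamics by an expansion in $1/\tau$.

Several ingredients are borrowed. We use the influence functional of Feynman and Vernon [9], and the exchange of reservoirs is a version in time of IMS localization [10]. Polymer expansions around a Markov approximation appear in [11] and [2], where the small parameter is $\lambda$. Suppressing transitions by random signs is the idea of random dynamical decoupling [12]. The passage from a fluctuation symmetry to linear response follows [13, 14].

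Our constants are not quantitative. The weak-coupling asymptotics of [1], such as $D=O(\lambda^{-2})$, are not rederived here.

## 2 Definition of the model

### 2.1 The particle

The particle has Hilbert space $\ell^2(\mathbb Z^d)$ and position operator $X$. The projection onto the site $z$ is $1_z$. For a function $f$ on the torus $\mathbb T^d$, let $M_f$ be multiplication by $f$ in momentum space. The kinetic energy is $T=M_\varepsilon$, where
$$
\varepsilon(k)=\sum_y\hat\varepsilon(y)e^{-ik\cdot y},\qquad T(z,z')=\hat\varepsilon(z-z').
$$
Subtracting a constant, we take $\hat\varepsilon(0)=0$.

### 2.2 The reservoirs

Each site $z$ carries a free Bose field with dispersion $|q|$, at inverse temperature $\beta\in(0,\infty)$. The formal Hamiltonian is
$$
H=T-F\cdot X+H_{\rm R}+\lambda\sum_z1_z\otimes\big(a_z(\phi)+a_z^*(\phi)\big),
$$
where $\phi$ is a form factor. The field correlation function is
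$$
c(t)=\int dq\,|\phi(q)|^2\Big(\frac{e^{-it|q|}}{1-e^{-\beta|q|}}+\frac{e^{it|q|}}{e^{\beta|q|}-1}\Big)=\int_{\mathbb R}e^{-i\omega t}J(\omega)\,d\omega .
$$
Here $J\ge0$ and $J(-\omega)=e^{-\beta\omega}J(\omega)$. In the notation of [1], $c(t)=\hat\psi(-t)$.

We need a slightly more general notion. A *reservoir* is a piecewise continuous family of vectors $h_u$, indexed by time, in a Hilbert space $\mathfrak h$. Its *covariance* is $C(u',u)=\langle h_{u'},h_u\rangle$. With it come the Fock space over $\ell^2(\mathbb Z^d)\otimes\mathfrak h$, the vacuum $\Omega$, and the fields $\Psi_z(h)=a_z(h)+a_z^*(h)$. Every continuous positive-definite kernel is a covariance, and covariances add under direct sums.

The thermal reservoir, in the Araki–Woods representation [15], is
$$
\mathfrak h=L^2(\mathbb R),\qquad h_u(\omega)=e^{i\omega u}\sqrt{J(\omega)},\qquad C(u',u)=c(u'-u).
$$

### 2.3 Effective dynamics

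Let $U(t_+,t_-)$ be the propagator of $T-F\cdot X+\lambda\sum_z1_z\Psi_z(h_u)$. For $T=0$ it equals $\sum_z e^{i(t_+-t_-)F\cdot z}\,1_z\otimes W_z(t_+,t_-)$, where
$$
W_z(t_+,t_-)=\exp\Big(-i\lambda\Psi_z\Big(\int_{t_-}^{t_+}h_u\,du\Big)-i\lambda^2\iint_{t_-<u<u'<t_+}\operatorname{Im}C(u',u)\Big).
$$
Since $T$ is bounded, its Dyson series defines the unitary $U$ for every $\lambda$ and $F$:
$$
U(t_+,t_-)=\int\mu(d\gamma)\,|\gamma(t_+)\rangle\langle\gamma(t_-)|\otimes W(\gamma),\qquad
\mu(d\gamma)=e^{i\int F\cdot\gamma(u)\,du}\prod_j\big(-i\hat\varepsilon(y_j)\,dt_j\big).\tag{2.1}
$$
The integral runs over lattice paths $\gamma$ with finitely many jumps $y_j$, made at times $t_j$. The unitary $W(\gamma)$ is the time-ordered product of the $W_z$ along the path. For a fixed starting point, $\mu$ has total variation at most $e^{\|\hat\varepsilon\|_1(t_+-t_-)}$.

For a pair of paths put $n_z(u)=\delta_{\gamma(u),z}$ and $n'_z(u)=\delta_{\gamma'(u),z}$. Both are set to zero outside the time interval of the respective path. The Weyl relations give $\langle W(\gamma')\Omega,W(\gamma)\Omega\rangle=e^{-S_C}$, where
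$$
S_C=\lambda^2\iint_{u<u'}\sum_z\big(n_z(u')-n'_z(u')\big)\Big(C(u',u)\,n_z(u)-\overline{C(u',u)}\,n'_z(u)\Big)\,du\,du'.\tag{2.2}
$$
Note that the integrand vanishes when the two paths coincide at the *later* time $u'$.

For a density matrix $\rho$ of the particle and the thermal reservoir, we define
$$
\langle O(t)\rangle=\operatorname{Tr}\big[\rho\,\langle\Omega|U(t,0)^*O\,U(t,0)|\Omega\rangle\big].
$$
This is the infinite-volume dynamics of [1]. Indeed, (2.1) and (2.2) also describe the finite-volume model, with confined paths and the finite-volume correlation function. The latter converges locally uniformly to $c$ by Assumption B of [1]. Since $|e^{-S_C}|\le1$, dominated convergence identifies the limit.

## 3 Assumptions and Results

### 3.1 Assumptions

**Assumption A** *[Dispersion law].* The function $\varepsilon$ is real, even and real-analytic. The set $\operatorname{supp}\hat\varepsilon$ spans $\mathbb R^d$.

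The last condition says that no directional derivative of $\varepsilon$ vanishes identically. Evenness is used only in Theorem 3.3.

**Assumption B** *[Reservoir correlations].* The function $c$ is not identically zero, and $|c(t)|\le Ce^{-g_{\rm R}|t|}$ for some $g_{\rm R}>0$.

Both assumptions are in force from now on. We call $\rho$ *exponentially localized* if $|\rho(x,x')|\le Ce^{-\nu(|x|+|x'|)}$ for some $\nu>0$. All constants below can be chosen uniformly for $(\lambda,F)$ in compact subsets of $(\mathbb R\setminus\{0\})\times\mathbb R^d$.

### 3.2 Results

**Theorem 3.1** *[Approach to NESS].* Let $\lambda\ne0$ and $F\in\mathbb R^d$. There are $C,g>0$ and a real-analytic probability density $\zeta$ on $\mathbb T^d$ such that
$$
\Big|\langle M_f(t)\rangle-\int_{\mathbb T^d} f\zeta\,dk\Big|\le Ce^{-gt}\|f\|_\infty
$$
for every density matrix $\rho$, every $f\in L^\infty(\mathbb T^d)$ and every $t\geq0$.

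**Theorem 3.2** *[Diffusion].* Let $\lambda\ne0$ and $F\in\mathbb R^d$, and put $v=\int\zeta\,\nabla\varepsilon\,dk$. There is a strictly positive-definite matrix $D$ with the following properties.

*i.* For exponentially localized $\rho$,
$$
\langle X(t)\rangle=vt+O(1),\qquad\big\langle(X^i(t)-v^it)(X^j(t)-v^jt)\big\rangle=2D^{ij}t+O(1).
$$

*ii.* For every $\rho$, the law of $(X(t)-vt)/\sqrt t$ converges to the centred Gaussian with covariance $2D$.

*iii.* If $\operatorname{supp}\hat\varepsilon$ generates the group $\mathbb Z^d$ and $\rho$ is exponentially localized, then, uniformly in $x$,
$$
\langle1_x(t)\rangle=\frac{\exp\big(-\frac1{4t}(x-vt)\cdot D^{-1}(x-vt)\big)}{(4\pi t)^{d/2}\sqrt{\det D}}+O\big(t^{-(d+1)/2}\big).
$$

Moreover, $v$ and $D$ are continuous in $(\lambda,F)$.

**Theorem 3.3** *[Drift and Einstein relation].* Let $\lambda\ne0$.

*i.* For every $F\ne0$,
$$
0<F\cdot v(F)\le4\lambda^2\|\hat\varepsilon\|_1\int_0^\infty|c(t)|\,dt .
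$$

*ii.* Let $\rho=|0\rangle\langle0|$. For small $\nu,F\in\mathbb R^d$, the limit $P_F(\nu)=\lim_{t\to\infty}t^{-1}\log\langle e^{\nu\cdot X(t)}\rangle$ exists, is analytic in $\nu$, and satisfies
$$
P_F(\nu)=P_F(-\nu-\beta F).
$$

*iii.* As $F\to0$, $v(F)=\beta D(F)F+O(|F|^2)$. In particular, $v$ is differentiable at $F=0$ and (1.1) holds.

Our $D$ is normalized as in the Green–Kubo formula of [1, Theorem 3.4]. The Abel limit displayed in [1, Theorem 3.3] equals $2D$.

## 4 Strategy of proofs and discussion

### 4.1 Insertions

Absolute bounds on (2.1) grow exponentially in time. The following device lets us use unitarity instead.

A *monomial* is a finite product of factors $e^{ik\cdot\gamma(u)}$ and $e^{ik\cdot\gamma'(u)}$ with $k\in\mathbb R^d$. Suppose that a functional $\Phi(\gamma,\gamma')$ is an integral of monomials against a complex measure. Its *mass* $[\Phi]$ is the infimum of the total variations of such measures.

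Mass is countably subadditive and submultiplicative, so $[e^\Phi-1]\le e^{[\Phi]}-1$. An indicator such as $\delta_{\gamma(u)-\gamma'(u'),z}$ has mass at most $1$, by its Fourier representation. Hence
$$
[S_C]\le4\lambda^2\iint_{u<u'}|C(u',u)|\,du\,du'.\tag{4.1}
$$

Let $I=[t_-,t_+]$. We define $\mathcal Z_I[\Phi](O)$ from $U^*OU$ as follows. Expand $U$ in paths $\gamma$ and $U^*$ in paths $\gamma'$, and multiply the integrand by $\Phi$. Then take the vacuum expectation in a specified set of reservoirs. We write $e_\kappa=e^{i\kappa\cdot(\gamma(t_+)-\gamma(t_-))}$. For real $\kappa$ this is a monomial.

**Lemma 4.1.** One has $\|\mathcal Z_I[\Phi]\|\le[\Phi]$. For $\kappa$ in a fixed complex neighbourhood of $0$, the map $\mathcal Z_I[\Phi e_\kappa]$ is analytic in $\kappa$, and
$$
\|\mathcal Z_I[\Phi e_\kappa]-\mathcal Z_I[\Phi]\|\le[\Phi]\,(e^{C|\kappa||I|}-1).
$$
The same holds if the two propagators run over different subintervals of $I$.

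*Proof.* A monomial inserts unitaries $e^{ik\cdot X}$ into the two propagators, which therefore remain unitary. This gives the first bound. The factor $e_\kappa$ replaces $\hat\varepsilon(y)$ by $e^{i\kappa\cdot y}\hat\varepsilon(y)$ in one propagator. By Assumption A, this is an analytic perturbation of $T$ of norm at most $C|\kappa|$. Its Dyson series gives the remaining claims. ∎

### 4.2 Exchanging the reservoirs

Let $\tau\ge1$ and $\ell=4\tau$. The *blocks* are the translates of $[-2\tau,2\tau]$ by multiples of $\ell$. Define
$$
\chi(u)=\begin{cases}1,&|u|\le\tau,\\ \cos\frac{\pi(|u|-\tau)}{2\tau},&\tau\le|u|\le2\tau,\\0,&\text{otherwise},\end{cases}
\qquad
\tilde\chi(u)=1_{\{|u|\le\tau\}}\cos\frac{\pi u}{2\tau}.
$$
Let $(\chi_j)$ list the functions $\chi(\cdot-n\ell)$ and $\tilde\chi(\cdot-2\tau-n\ell)$, $n\in\mathbb Z$. Then $u\mapsto(\chi_j(u))_j$ is a curve on the unit sphere of $\ell^2$, with speed at most $\pi/(2\tau)$.

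Replace the thermal reservoir by independent copies, the $j$-th one coupled through $\chi_j(u)h_u$. The true covariance exceeds the new one by
$$
\Delta(u',u)=\tfrac12\sum_j\big(\chi_j(u')-\chi_j(u)\big)^2c(u'-u),\qquad|\Delta(u',u)|\le C\tau^{-2}(u'-u)^2e^{-g_{\rm R}|u'-u|}.\tag{4.2}
$$

Three copies act in the block $[-2\tau,2\tau]$. The *old* one acts before time $-\tau$ and is shared with the preceding block. The *inner* one is coupled through $\chi$ and acts in this block only. The *new* one acts after time $\tau$ and is shared with the next block.

Let $\mathscr K$ be the Hilbert space of the particle and one shared copy. Different shared copies are identified by time translation. Let $Y$ be the block propagator applied to the vacua of the inner and new copies; it is an isometry on $\mathscr K$. For $O$ acting on the particle and the new copy, put
$$
\mathcal T(O)=Y^*OY .
$$
This is a unital positive map on $\mathscr B(\mathscr K)$. A lattice translation of the particle and the fields changes $Y$ only by a phase. Hence $\mathcal T$ preserves the algebra $\mathfrak A\subset\mathscr B(\mathscr K)$ of translation-invariant operators.

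### 4.3 The Doeblin bound

**Proposition 4.2.** Let $\hat\varepsilon(y)\ne0$ and $0<\alpha<1$. There are $\delta\in(0,\frac12]$ and $\tau_0$ such that the following holds for every $\tau\ge\tau_0$. There are operators $E_x\ge0$ on $\mathscr K$ with $\sum_xE_x=1$, and a state $\mathfrak r_0$ on $\mathscr B(\mathscr K)$ with lattice translates $\mathfrak r_x$, such that
$$
\|\mathcal T-\delta\Pi\|\le1-\delta+\alpha\delta,\qquad\text{where}\quad\Pi(O)=\tfrac12\sum_x\mathfrak r_x(O)\,(E_x+E_{x+y}).
$$

In words, with probability $\delta$ the particle is located and then restarted in a standard state, either at the same site or shifted by $-y$. The restart gives mixing. The two alternatives give $D>0$. Since $\delta$ does not depend on $\tau$, the error (4.2) can be made small compared with $\delta$.

## 5 The Markovian dynamics: proof of Proposition 4.2

Throughout this section $\Gamma=\{0,y\}$, and we work in the block $[-2\tau,2\tau]$. For a family $K=(K_x)_{x\in\mathbb Z^d}$ of operators put
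$$
\|K\|_{\rm col}=\Big\|\sum_xK_x^*K_x\Big\|^{1/2}.
$$
If $K$ is random, an expectation is included in the sum. One has $\|\sum_xK_x^*OK'_x\|\le\|K\|_{\rm col}\|K'\|_{\rm col}\|O\|$.

### 5.1 Potentials produced by thermal fluctuations

Let $\mathcal P$ be the real linear span of the translates of
$$
b(u)=\int e^{i\omega u}J(\omega)J(-\omega)e^{-\omega^2}d\omega .
$$
The function $b$ is real, even and not identically zero. Up to a constant it is the convolution of $c$, $\bar c$ and a Gaussian. So $b$ and its derivative $\dot b$ decay exponentially.

**Lemma 5.1.** *i.* For every $t$, the space $\mathcal P$ is dense in the real space $L^1((-\infty,t])$.

*ii.* For $b_1,\dots,b_n\in\mathcal P$ and small $\sigma>0$, the kernel $c(u'-u)-\sigma^2\lambda^{-2}\sum_j\dot b_j(u')\dot b_j(u)$ is positive-definite.

*Proof.* *i.* Suppose that $f\in L^\infty$ is supported in $(-\infty,t]$ and annihilates $\mathcal P$. Then $b*f=0$. For small $\operatorname{Re}z>0$, the integrals $\int e^{zu}b(u)\,du$ and $\int e^{zu}f(u)\,du$ converge absolutely, and their product vanishes. Both are analytic in $z$, and the first is not identically zero. Hence $f=0$.

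*ii.* Since $J$ is bounded, $\dot b_j(u)=\langle f_j,h_u\rangle$ for some $f_j\in L^2(\mathbb R)$. Therefore $|\sum_ua_u\dot b_j(u)|^2\le\|f_j\|^2\|\sum_ua_uh_u\|^2$ for all finite linear combinations. ∎

For $\Theta=(\Theta_z)_{z\in\Gamma}\in\mathcal P^\Gamma$, let $Y_x(\Theta)$ be the isometry $Y$ with the additional potential
$$
-\chi(u)\sum_{z\in\Gamma}\dot\Theta_z(u)\,1_{x+z}.
$$

**Lemma 5.2.** Let $K_x=\sum_iw_iY_x(\Theta^i)$ be a finite sum, where $\Theta^i\in\mathcal P^\Gamma$ and $w_i\in\mathbb C$ do not depend on $\tau$, and $\sum_iw_i=0$. For every $\alpha>0$ there are $\delta_1>0$, independent of $\tau$, and a positive map $\Xi$ such that
$$
\mathcal T-\delta_1\Xi\ \text{ is positive},\qquad\Big\|\Xi-\sum_xK_x^*(\cdot)K_x\Big\|\le\alpha .
$$

*Proof.* Let $b_1,\dots,b_n\in\mathcal P$ span all the $\Theta^i_z$. Let $\xi_{z,j}$, for $z\in\mathbb Z^d$ and $j\le n$, be independent centred Gaussians of variance $\sigma^2$. In the inner copy, replace $c$ by the kernel of Lemma 5.1 *ii*, and add the potential $-\chi(u)\sum_{z,j}\xi_{z,j}\dot b_j(u)1_z$. Call the resulting isometry $\tilde Y(\xi)$.

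Put $l_{z,j}=\int\chi\dot b_j\,n_z\,du$, and define $l'_{z,j}$ in the same way with $n'_z$. The part removed from the covariance contributes $\frac{\sigma^2}2\sum_{z,j}(l_{z,j}-l'_{z,j})^2$ to (2.2). Averaging over $\xi$ restores exactly this term. Thus
$$
\mathcal T(O)=\mathbb E\big[\tilde Y(\xi)^*O\tilde Y(\xi)\big].
$$

Adding the potential that defines $Y_x(\Theta^i)$ amounts to a shift of finitely many $\xi_{z,j}$, all with $z\in x+\Gamma$. Let $g_{x,i}$ be the density of the shifted Gaussian measure with respect to the original one, and let $g_x=\sum_iw_ig_{x,i}$. Then $\mathbb Eg_x=0$, and $g_x,g_{x'}$ are independent unless $x-x'\in\{0,\pm y\}$. The Gram matrix of the $g_x$ therefore has norm at most $\delta_1^{-1}:=1+3\,\mathbb E|g_0|^2$.

Set $\tilde K_x=\mathbb E[g_x\tilde Y(\xi)]$ and $\Xi(O)=\sum_x\tilde K_x^*O\tilde K_x$. For $O\ge0$, apply Bessel's inequality to the random vector $O^{1/2}\tilde Y(\xi)\psi$. This gives $\delta_1\Xi(O)\le\mathcal T(O)$.

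It remains to compare the two maps. We have $\sum_xK_x^*(\cdot)K_x=\mathcal Z[\Phi]$, where
$$
\Phi=\sum_x\overline{\Phi_x(\gamma')}\,\Phi_x(\gamma),\qquad\Phi_x=\sum_iw_i\Big(e^{i\sum_{z\in\Gamma}\int\chi\dot\Theta^i_z\,n_{x+z}\,du}-1\Big).
$$
Expand the exponentials. Each term contains at least one occupation number. Its sum over $x$ is a product of indicators of differences of positions, and so has mass at most $1$. Hence
$$
[\Phi]\le\Big(\sum_i|w_i|\exp\sum_z\|\dot\Theta^i_z\|_1\Big)^2 .
$$
In $\Xi$ the two propagators are averaged over $\xi$ separately. This replaces $(l-l')^2$ by $l^2+l'^2$, so
$$
\Xi=\mathcal Z\big[\Phi\,e^{-\sigma^2\sum_{z,j}l_{z,j}l'_{z,j}}\big].
$$
The exponent has mass at most $\sigma^2\sum_j\|\dot b_j\|_1^2$. By Lemma 4.1 it suffices to take $\sigma$ small, independently of $\tau$. ∎

### 5.2 Local changes of the hopping

A *multiplier* is a function $m(z,z';u)$ that is Hermitian in $(z,z')$, has modulus at most $1$, and equals $1$ unless $z\in\Gamma$ or $z'\in\Gamma$. Let $Y_x^m(u)$ be the evolution from time $-2\tau$ to time $u$ with hopping amplitudes $m(z-x,z'-x;u)\,\hat\varepsilon(z-z')$. We write $Y_x^m=Y_x^m(2\tau)$. With $|\cdot|$ denoting the supremum over $z,z'$, put
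$$
N_m(u)=1+\int_{-2\tau}^u|m-1|\,du' .
$$

We use the seminorms
$$
|\psi|_x=\sum_{z\in x+\Gamma}\Big(\|\hat\varepsilon\|_1\|1_z\psi\|+\sum_{z'}|\hat\varepsilon(z-z')|\,\|1_{z'}\psi\|\Big).
$$
They satisfy $\sum_x|\psi|_x^2\le C\|\psi\|^2$. The hopping operators of two multipliers $m,m'$ differ on $\psi$ by at most $|m-m'|\,|\psi|_x$.

**Lemma 5.3.** Uniformly in $\tau$,
$$
\Big(\sum_x|Y^m_x(u)\psi|_x^2\Big)^{1/2}\le CN_m(u)\|\psi\|,\qquad\|Y^{m'}-Y^m\|_{\rm col}\le C\int|m'-m|\,N_m\,du .
$$

*Proof.* Let $\psi(u)$ be the unmodified evolution of $\psi$; it does not depend on $x$. Duhamel's formula gives
$$
|Y_x^m(u)\psi|_x\le|\psi(u)|_x+C\int_{-2\tau}^u|m-1|\,|\psi(u')|_x\,du' .
$$
Taking the $\ell^2$-norm in $x$ proves the first bound. Similarly, $\|(Y_x^{m'}-Y_x^m)\psi\|\le\int|m'-m|\,|Y_x^m(u)\psi|_x\,du$, which proves the second. ∎

Given real functions $\Theta_z(u)$ that vanish for $z\notin\Gamma$, put $m^\Theta=e^{-i(\Theta_z-\Theta_{z'})}$. We claim that
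$$
\lim_{\tau\to\infty}\|Y(\Theta)-Y^{m^\Theta}\|_{\rm col}=0\qquad\text{for }\Theta\in\mathcal P^\Gamma.\tag{5.1}
$$
To see this, let $\tilde\Theta(u)=\Theta(0)+\int_0^u\chi\dot\Theta$, and regard it as the operator $\sum_{z\in\Gamma}\tilde\Theta_z(u)1_{x+z}$. A gauge transformation gives
$$
Y_x(\Theta)=e^{i\tilde\Theta(2\tau)}\,Y_x^{m^{\tilde\Theta}}\,e^{-i\tilde\Theta(-2\tau)}.
$$
On $[-\tau,\tau]$ we have $\tilde\Theta=\Theta$. On the rest of the block both functions are exponentially small in $\tau$. Since $N_m\le C\tau$, Lemma 5.3 yields (5.1).

### 5.3 Selection of paths

Let $\eta,R>0$ and $t_1=2R+2\eta$. Divide $[0,t_1]$ into four consecutive intervals $I_1,I_1',I_2,I_2'$, of lengths $R,\eta,R,\eta$. For $t_*>t_1$ put $I_3=[t_1,t_*]$.

For $a\in\Gamma$ and $\Theta\in\mathcal P^\Gamma$, we define $\hat K^a_x(\Theta)$ from $Y$ in two steps. First, restrict the path integral to paths with
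$$
\gamma=x+a\ \text{ on }I_1,\qquad\gamma=x\ \text{ on }I_2,\qquad\gamma\notin x+\Gamma\ \text{ on }I_3.\tag{5.2}
$$
Second, use the multiplier $m^\Theta$ after time $t_*$. The result has the form
$$
\hat K_x^a(\Theta)=(\text{contraction})\cdot1_{x+a}\cdot(\text{unmodified evolution up to time }0).\tag{5.3}
$$
In particular $\|\hat K^a(\Theta)\|_{\rm col}\le1$.

Lemma 5.1 approximates a prescribed phase only up to a finite time, and leaves an uncontrolled tail. The interval $I_3$ serves to make that tail harmless.

**Lemma 5.4.** Given $\eta,R,\alpha>0$, there are $t_*$, finite families $\Theta^\theta,\Theta^s\in\mathcal P^\Gamma$, and coefficients $w^a_\theta$ with $\sum_\theta w^a_\theta=0$, such that for $a\in\Gamma$ and all large $\tau$,
$$
\Big\|\sum_\theta w^a_\theta\,Y(\Theta^\theta+\Theta^s)-\hat K^a(\Theta^s)\Big\|_{\rm col}\le\alpha .
$$
Here the index $s$ is uniformly distributed on its finite range.

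*Proof.* Let $\theta=(\theta_1,\theta_2)$ run over the $81$ pairs with $\theta_i\in\{0,\frac{2\pi}3,\frac{4\pi}3\}^\Gamma$. Given $\alpha_1>0$, we make four choices, in this order.

1. Choose $\Theta^\theta$ so close to $\theta_11_{I_1'}+\theta_21_{I_2'}$ in $L^1((-\infty,t_1])$ that the error is at most $\alpha_1/(1+2t_1)$.
2. Choose $t_*$ such that $\int_{t_*}^\infty(1+2u)|\Theta^\theta(u)|\,du\le\alpha_1$ for all $\theta$.
3. Divide $I=I_1\cup I_2\cup I_3$ into cells of length at most $r$, where $r$ is fixed below in terms of $t_*$ and $\alpha_1$. On each cell, and for each $z\in\Gamma$, let $s_z$ be $0$ or $\pi$, independently and with equal probabilities. Put $s=0$ outside $I$.
4. For each $s$, choose $\Theta^s$ within $\alpha_1/(1+2t_*)$ of $s$ in $L^1((-\infty,t_*])$.

Choices 1 and 4 are possible by Lemma 5.1 *i*.

*Step 1: removing the approximation errors.* Define
$$
\Theta^\sharp=\begin{cases}0&\text{for }u<0,\\ \theta_i&\text{on }I_i',\\ \Theta^\theta+s&\text{on }I,\\ \Theta^s&\text{for }u>t_*,\end{cases}
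$$
and let $m=m^{\Theta^\sharp}$. Then $N_m(u)\le1+2\max(u,0)$. By (5.1) and Lemma 5.3, for large $\tau$,
$$
\|Y(\Theta^\theta+\Theta^s)-Y^m\|_{\rm col}\le C\alpha_1 .
$$

*Step 2: averaging the signs.* Let $\bar m=\mathbb E\,m$ on $I$, and $\bar m=m$ elsewhere. On $I$, the multiplier $\bar m$ forbids all jumps into, out of and within $\Gamma$, and leaves the other jumps unchanged. After $t_*$ the evolutions for $m$ and $\bar m$ are the same unitary. So it suffices to compare them at time $t_*$.

Fix $x$. The vector $\bar\psi(u)=Y_x^{\bar m}(u)\psi$ does not depend on $s$ for $u\le t_*$. Let $Q(u)$ be the difference of the two hopping operators. It has mean zero and depends only on the signs in the cell containing $u$. Write $U^m,U^{\bar m}$ for the two propagators, and $u_j$ for the right endpoint of cell $j$.

On cell $j$ we have $\|U^m(u_j,u)-U^{\bar m}(u_j,u)\|\le Cr$. Duhamel's formula therefore gives
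$$
\big(Y_x^m(t_*)-Y_x^{\bar m}(t_*)\big)\psi=-i\sum_jU^m(t_*,u_j)\,\psi_j+O\Big(r\int_0^{t_*}|\bar\psi(u)|_x\,du\Big),
$$
where
$$
\psi_j=\int_{\text{cell }j}U^{\bar m}(u_j,u)\,Q(u)\,\bar\psi(u)\,du .
$$
The vector $\psi_j$ has mean zero and depends only on the signs in cell $j$. The unitary $U^m(t_*,u_j)$ depends only on later cells. Hence the terms of the sum are orthogonal in mean square, and its mean square norm is
$$
\sum_j\mathbb E\|\psi_j\|^2\le r\int_0^{t_*}|\bar\psi(u)|_x^2\,du .
$$
Summing over $x$ with Lemma 5.3, we obtain $\|Y^m-Y^{\bar m}\|^2_{\rm col}\le C(t_*)\,r$ for $r\le1$. We fix $r$ so that this is at most $\alpha_1^2$.

*Step 3: Fourier selection.* Let $\mathbf d_i\in\{-1,0,1\}^\Gamma$ be the change of the vector $(n_{x+z})_{z\in\Gamma}$ during $I_i'$. In $Y_x^{\bar m}$, the weight of a path depends on $\theta$ only through the factor $e^{-i\theta_1\cdot\mathbf d_1-i\theta_2\cdot\mathbf d_2}$. Let $\mathbf e_0,\mathbf e_y$ be the unit vectors of $\mathbb R^\Gamma$, and put
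$$
w^a_\theta=\tfrac1{81}\exp\big(i\theta_1\cdot(\mathbf e_0-\mathbf e_a)-i\theta_2\cdot\mathbf e_0\big).
$$
These coefficients sum to zero. They select the paths with $\mathbf d_2=-\mathbf e_0$ and $\mathbf d_1=\mathbf e_0-\mathbf e_a$.

The first condition means that the path enters $I_2'$ at $x$ and ends it outside $x+\Gamma$. Because of $\bar m$, the path then stays at $x$ throughout $I_2$ and avoids $x+\Gamma$ throughout $I_3$. The second condition now places it at $x+a$ at time $R$, and hence throughout $I_1$. These are the conditions (5.2), so
$$
\sum_\theta w_\theta^a\,Y_x^{\bar m}=\hat K^a_x(\Theta^s).
$$
Since $\sum_\theta|w_\theta^a|=1$, the lemma follows for small $\alpha_1$. ∎

### 5.4 Loss of memory

Start with the thermal reservoir in its vacuum, hold the particle at one site for a time $R$, and release it for a time $\eta$. Let $q_a$ be the probability of finding it at $0$ if it was held at $a$. Let $q'$ be the probability of finding it outside $\Gamma$ if it was held at $0$.

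In (2.2), only times $u'$ after the release contribute. Thus $|S_C|\le C\eta$, uniformly in $R$. By (2.1), the probability of zero displacement is $1+O(\eta)$, and that of each displacement $\pm y$ is $\eta^2|\hat\varepsilon(y)|^2+O(\eta^3)$. Note that $-y\notin\Gamma$. We can therefore fix $\eta$ and $q_*\in(0,1)$ such that
$$
q_a\,q'\ge q_*\qquad\text{for both }a\in\Gamma\text{ and all }R.\tag{5.4}
$$

**Lemma 5.5.** Let $\tau>t_*$. There are $E_x$ and $\mathfrak r_x$ as in Proposition 4.2, independent of $a$, such that the map $\Pi^a(O)=\sum_x\mathfrak r_x(O)E_{x+a}$ satisfies
$$
\Big\|\mathbb E\sum_x\hat K^a_x(\Theta^s)^*(\cdot)\,\hat K^a_x(\Theta^s)-q_aq'\,\Pi^a\Big\|\le Ce^{-g_{\rm R}R/2}.
$$
The constant $C$ does not depend on $R$, $t_*$, $\tau$ or the $\Theta^s$.

*Proof.* Cut the block into three periods at the times $0$ and $R+\eta$. Consider the terms of (2.2) for the inner copy in which $u$ and $u'$ lie in different periods. Both paths satisfy (5.2), so the terms with $u'\in I_1\cup I_2$ vanish. In the remaining terms, $u'-u\ge R$. As in (4.1), their sum $S_\times$ has mass at most $Ce^{-g_{\rm R}R/2}$.

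Inserting a monomial preserves the form (5.3), with a last factor that is an isometry independent of $x$. The column norm thus stays at most $1$. Multiplying the integrand by $e^{S_\times}$ therefore changes the map by at most $e^{[S_\times]}-1$.

After this multiplication the integral factorizes over the three periods. Here we use that the old copy acts only in the first period and the new copy only in the third.

- The first period gives $E_{x+a}$, where $E_x=\mathcal Z_{[-2\tau,0]}[1](1_x)$. These operators are positive and sum to $1$.
- The second period gives the number $q_a$.
- The third period, averaged over $s$, gives a positive functional of $O$ that does not depend on $a$ and is covariant in $x$. The evolution after $t_1$ preserves the norm, so this functional takes the value $q'$ at $O=1$. We call it $q'\mathfrak r_x$. ∎

*Proof of Proposition 4.2.* Fix $\eta$ and $q_*$ as in (5.4), and put $\alpha'=\alpha q_*/10$. Choose $R$ so that the error in Lemma 5.5 is at most $\alpha'$. Apply Lemma 5.4 with accuracy $\alpha'$; the corresponding maps then differ by at most $3\alpha'$.

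Now apply Lemma 5.2, with accuracy $\alpha'$, to each of the finitely many pairs $(a,s)$. Take the smallest $\delta_1$, decrease it if necessary so that $\delta_1\le\frac12$, and average over $s$. For all large $\tau$ we obtain positive maps $\Xi^a$ such that
$$
\mathcal T-\delta_1\Xi^a\ \text{ is positive},\qquad\|\Xi^a-q_aq'\Pi^a\|\le5\alpha' .
$$
Put $\Xi=\frac12\sum_{a}\frac{q_*}{q_aq'}\,\Xi^a$ and $\delta=\delta_1q_*$. Then $\mathcal T-\delta_1\Xi$ is positive, and $\|\Xi-q_*\Pi\|\le5\alpha'$. A positive map attains its norm at the identity, and $\Pi(1)=1$. Hence
$$
\|\mathcal T-\delta\Pi\|\le\|1-\delta_1\Xi(1)\|+5\delta_1\alpha'\le1-\delta+10\delta_1\alpha'=1-\delta+\alpha\delta.\qquad∎
$$

## 6 Expansion around the Markovian dynamics

We return to the thermal reservoir. For $0\le s\le1$, define
$$
G_t(\kappa,s)=\operatorname{Tr}\big[\rho\,\langle\Omega|U(t,0)^*M_f\,e^{i(\kappa-sF)\cdot X}\,U(t+s,s)|\Omega\rangle\big].
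$$
The parameter $s$ is needed only for Theorem 3.3.

**Proposition 6.1.** There is a bounded analytic function $p$ on a complex neighbourhood of $\kappa=0$, with $p(0)=0$, such that the following statements hold.

*i.* Let $f=1$ and let $\rho$ be exponentially localized. On a neighbourhood of $0$ independent of $t$ and $s$, the function $G_t(\cdot,s)$ is analytic and $|G_t(\kappa,s)|\le Ce^{t\operatorname{Re}p(\kappa)}$.

*ii.* There is a linear functional $f\mapsto\langle f\rangle_\infty$ such that $|G_t(0,0)-\langle f\rangle_\infty|\le Ce^{-gt}\|f\|_\infty$, uniformly in $\rho$.

*iii.* Let $f=1$. Suppose that $\kappa$ is real and that $\kappa\cdot y\notin2\pi\mathbb Z$ for some $y\in\operatorname{supp}\hat\varepsilon$. Then $|G_t(\kappa,0)|\le Ce^{-gt}$, uniformly on compact sets of such $\kappa$.

*Proof.* Once $\tau$ is fixed, bounded times are covered by Lemma 4.1. So let $t\ge2\ell$. Shift the blocks so that one ends at $t$, and divide $[0,t+s]$ into $B_1,\dots,B_N$. The first piece has length in $[\ell,2\ell)$. The last is a block extended by $[t,t+s]$. The others are ordinary blocks.

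*Step 1: polymers.* The true influence functional is that of Section 4.2 multiplied by $e^{-S_\Delta}$. Write $S_\Delta=\sum_{j\le j'}S_{jj'}$, where $S_{jj'}$ collects the times $u\in B_j$, $u'\in B_{j'}$. Put $\Phi_{jj'}=e^{-S_{jj'}}-1$. By (4.1) and (4.2), for large $\tau$,
$$
[\Phi_{jj'}]\le C\tau^{-1}e^{-5(j'-j)} .
$$
Expand $\prod(1+\Phi_{jj'})$, and cut each term at those boundaries between blocks that are crossed by none of its pairs $(j,j')$. This gives
$$
e^{-S_\Delta}=\sum\ \prod_I\big(1_{\{|I|=1\}}+\Phi_I\big),
$$
where the sum is over partitions of $\{1,\dots,N\}$ into intervals $I$. The functional $\Phi_I$ is the sum of $\prod\Phi_{jj'}$ over non-empty sets of pairs in $I$ that cross every internal boundary of $I$.

If $|I|=n$, each such set has $\sum(j'-j)\ge n-1$. Hence
$$
[\Phi_I]\le e^{-4(n-1)}\Big(\prod_{j\le j'\in I}\big(1+e^{4(j'-j)}[\Phi_{jj'}]\big)-1\Big)\le e^{-4(n-1)}(e^{Cn/\tau}-1)\le C\tau^{-1}e^{-3n}.
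$$

Let $\mathcal T_\kappa(O)=\mathcal T(Oe^{i\kappa\cdot X})e^{-i\kappa\cdot X}$; this is $\mathcal Z[e_\kappa]$ for one block. For $n$ consecutive ordinary blocks let $\mathcal V_n(\kappa)=\mathcal Z[\Phi_Ie_\kappa]$. These maps preserve $\mathfrak A$. By Lemma 4.1,
$$
\|\mathcal V_n(\kappa)\|\le C\tau^{-1}e^{-2n}\tag{6.1}
$$
for all real $\kappa$, and for complex $\kappa$ with $|\kappa|\tau$ small.

Consecutive intervals $I$ share only one copy of the reservoir, so their contributions compose as maps on $\mathfrak A$. The sum $Z_n$ of all contributions from $n$ ordinary blocks therefore satisfies
$$
Z_0=\mathrm{id},\qquad Z_n=\mathcal T_\kappa Z_{n-1}+\sum_{j=1}^n\mathcal V_j(\kappa)Z_{n-j}.
$$
Separating the intervals that contain $B_1$ and $B_N$, we get
$$
G_t(\kappa,s)=\sum_{j,j'\ge1,\ j+j'\le N}\mathcal I_j\big(Z_{N-j-j'}\,O_{j'}\big)+O(e^{-2N}\|f\|_\infty).\tag{6.2}
$$
The error term comes from the partition with a single interval.

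Here $\mathcal I_j$ is a linear functional on $\mathfrak A$, of norm at most $Ce^{-2j}\|e^{i\kappa\cdot X}\rho\|_1$. It depends on $t$ only through the length of $B_1$. The operator $O_{j'}$ is linear in $f$, has norm at most $Ce^{-2j'}\|f\|_\infty$, and depends on neither $t$ nor $\rho$. It lies in $\mathfrak A$, because $e^{-isF\cdot X}$ compensates the phase acquired from the force during $[t,t+s]$.

*Step 2: the transfer operator.* Consider sequences $(A_j)_{j\ge0}$ in $\mathfrak A$, with norm $\sup_je^{-j}\|A_j\|$. Define
$$
\mathcal L_\kappa(A_0,A_1,\dots)=\Big(\mathcal T_\kappa A_0+\sum_{n\ge1}\mathcal V_n(\kappa)A_{n-1},\ A_0,\ A_1,\dots\Big).
$$
Then $Z_nA$ is the zeroth component of $\mathcal L_\kappa^n(A,0,0,\dots)$. Let $\mathcal L^0_\kappa$ be the same operator without the $\mathcal V_n$. By (6.1), $\|\mathcal L_\kappa-\mathcal L^0_\kappa\|\le C/\tau$.

*Step 3: small $\kappa$.* Apply Proposition 4.2 with $\alpha=\frac12$. For $O\in\mathfrak A$ we have $\Pi(O)=\mathfrak r_0(O)1$. So $\mathcal T$ contracts the distance to $\mathbb C1$ by a factor $1-\delta/2$. As $\mathcal T$ is a unital contraction, $\mathcal T^nO$ converges to a multiple of $1$, with error at most $2(1-\delta/2)^n\|O\|$. Since $e^{-1}<1-\delta/2$, it follows that
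$$
\|(\mathcal L^0_0)^n-\mathbb P\|\le2(1-\delta/2)^n
$$
for a rank-one projection $\mathbb P$ of norm $1$.

Thus the resolvent of $\mathcal L^0_0$ is bounded, in terms of $\delta$ alone, on the region $|z|\ge1-\delta/4$, $|z-1|\ge\delta/8$. Now fix $\tau$ large in terms of $\delta$, and then take $\kappa$ small. By analytic perturbation theory [16], $\mathcal L_\kappa$ has a simple eigenvalue $e^{\ell p(\kappa)}$ within $\delta/8$ of $1$, and
$$
Z_n=e^{n\ell p(\kappa)}\,\mathbb Q(\kappa)+O\big((1-\delta/4)^n\big).
$$
Here $\mathbb Q(\kappa)$ is bounded and has rank at most one. Substituting into (6.2) and summing the geometric series gives
$$
G_t(\kappa,s)=e^{N\ell p(\kappa)}\,\mathcal A\,\mathcal A'(f)+O\big((1-\delta/4)^N\|f\|_\infty\big).\tag{6.3}
$$
The factors are bounded. Apart from $\kappa$ and $s$, the number $\mathcal A$ depends only on $\rho$ and $|B_1|$, while the linear functional $\mathcal A'$ depends on neither.

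Take $\kappa=0$, $s=0$ and $f=1$. Then $G_t=1$. Letting $N\to\infty$ with $|B_1|$ fixed, we find $p(0)=0$ and $\mathcal A\mathcal A'(1)=1$. Statement *ii* follows, with $\langle f\rangle_\infty=\mathcal A'(f)/\mathcal A'(1)$. Statement *i* follows from (6.3), because $|e^{\ell p(\kappa)}|\ge1-\delta/8$.

*Step 4: real $\kappa$.* By compactness, we may assume that $|\cos(\kappa\cdot y/2)|\le1-2\alpha$ for fixed $y\in\operatorname{supp}\hat\varepsilon$ and $\alpha\in(0,\frac12)$. Apply Proposition 4.2 with these $y$ and $\alpha$. For $O\in\mathfrak A$,
$$
\Pi(Oe^{i\kappa\cdot X})=\mathfrak r_0(Oe^{i\kappa\cdot X})\,\frac{1+e^{-i\kappa\cdot y}}2\sum_xe^{i\kappa\cdot x}E_x .
$$
This has norm at most $(1-2\alpha)\|O\|$. Hence $\|\mathcal T_\kappa\|\le1-\alpha\delta$ on $\mathfrak A$, and so $\|\mathcal L_\kappa^0\|\le1-\alpha\delta$.

We are free to choose a new $\tau$, since $G_t$ does not depend on it. For large $\tau$ we get $\|\mathcal L_\kappa\|\le1-\alpha\delta/2$. Statement *iii* then follows from (6.2). ∎

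## 7 Proof of main results

### 7.1 Proof of Theorems 3.1 and 3.2

*Proof of Theorem 3.1.* By Proposition 6.1 *ii*, the momentum densities converge exponentially fast in $L^1$ to a probability density $\zeta$ that does not depend on $\rho$.

To prove analyticity, let $S_y$ be the translation of the particle by $y$, and put $\zeta_y=\lim_{t}\langle S_y(t)\rangle$. These are the Fourier coefficients of $\zeta$. Take $\rho=|0\rangle\langle0|$. By the Cauchy–Schwarz inequality, and Lemma 4.1 with imaginary $\kappa$,
$$
|\langle S_y(t)\rangle|\le2\,\big\langle1_{\{|X|\ge|y|/2\}}(t)\big\rangle^{1/2}\le Ce^{Ct-g'|y|}
$$
for some $g'>0$. Therefore $|\zeta_y|\le Ce^{Ct-g'|y|}+Ce^{-gt}$ for all $t$. Choosing $t$ to be a small multiple of $|y|$ shows that $\zeta_y$ decays exponentially. ∎

*Proof of Theorem 3.2.* Let $f=1$ and let $\rho$ be exponentially localized. The functions $G_t(\kappa,0)e^{-tp(\kappa)}$ are analytic, uniformly bounded, and equal to $1$ at $\kappa=0$. By Cauchy's estimate, on a smaller complex ball and uniformly in $t$,
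$$
\langle e^{i\kappa\cdot X(t)}\rangle=\exp\big(tp(\kappa)+O(|\kappa|)\big),\tag{7.1}
$$
with an analytic error term.

Write $p(\kappa)=iv\cdot\kappa-\kappa\cdot D\kappa+O(|\kappa|^3)$. Differentiating the logarithm of (7.1) shows that the mean is $vt+O(1)$ and the covariance is $2Dt+O(1)$. This proves *i*, and shows that $v$ and $D$ are real with $D\ge0$. Since $i[T,X]=M_{\nabla\varepsilon}$, we have $\frac d{dt}\langle X(t)\rangle=\langle M_{\nabla\varepsilon}(t)\rangle$. Theorem 3.1 then identifies $v$ with $\int\zeta\,\nabla\varepsilon$.

For fixed $t$, the moments are continuous in $(\lambda,F)$, by dominated convergence in (2.1). The error terms in *i* are locally uniform. So $v$ and $D$ are continuous.

Suppose that $w\cdot Dw=0$ for some $w\ne0$. By *i*, the variance of $w\cdot X(t)$ stays bounded. Hence, for all sufficiently small real $r$,
$$
|\langle e^{irw\cdot X(t)}\rangle|\ge\tfrac12\qquad\text{for all }t .
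$$
By Assumption A, there is $y\in\operatorname{supp}\hat\varepsilon$ with $w\cdot y\ne0$. For small $r\neq0$, Proposition 6.1 *iii* then shows that the left side tends to zero. This contradiction proves $D>0$.

Replacing $\kappa$ by $\kappa/\sqrt t$ in (7.1) gives *ii* for localized states. These are dense in trace norm, and the dynamics is a trace-norm contraction. So *ii* holds for all $\rho$.

For *iii*, use Fourier inversion over $[-\pi,\pi]^d$. Outside a small ball, Proposition 6.1 *iii* applies and gives an exponentially small contribution. Inside the ball, (7.1) and $D>0$ show that the characteristic function differs from $e^{itv\cdot\kappa-t\kappa\cdot D\kappa}$ by at most $C(|\kappa|+t|\kappa|^3)e^{-g't|\kappa|^2}$, for some $g'>0$. The integral of this bound is $O(t^{-(d+1)/2})$. ∎

### 7.2 Proof of Theorem 3.3

Let $\rho=|0\rangle\langle0|$ and $f=1$. Let $L_{\rm R}$ be the second quantization of multiplication by $\omega$ on $L^2(\mathbb R)$. It satisfies $L_{\rm R}\Omega=0$ and
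$$
e^{isL_{\rm R}}U(t,0)e^{-isL_{\rm R}}=U(t+s,s).
$$
Let $\mathbb P_t(x,d\omega)$ be the joint spectral measure of $(X,L_{\rm R})$ in the vector $U(t,0)(\delta_0\otimes\Omega)$, with expectation $\mathbb E_t$. Put $B=\omega-F\cdot x$, the difference between the energy given to the reservoirs and the work done by the force. Then
$$
G_t(\kappa,s)=\mathbb E_t\big[e^{i\kappa\cdot x}e^{isB}\big].\tag{7.2}
$$

**Lemma 7.1.** One has $\mathbb P_t(-x,-d\omega)=e^{-\beta\omega}\,\mathbb P_t(x,d\omega)$.

*Proof.* Let $A_x=\langle x|U(t,0)|0\rangle$. Then $\mathbb P_t(x,\cdot)$ is the spectral measure of $L_{\rm R}$ in $A_x\Omega$.

By (2.1), $A_x$ lies in the von Neumann algebra generated by the operators $e^{i\Psi_z(h)}$, with $h$ in the real span of the $h_u$. On this algebra the vacuum is a $\beta$-KMS state for the dynamics generated by $L_{\rm R}$; see [15]. The KMS condition says that the spectral measure of $L_{\rm R}$ in $A_x^*\Omega$, reflected at $\omega=0$, equals $e^{-\beta\omega}\mathbb P_t(x,d\omega)$.

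Let $\mathcal C$ be complex conjugation on $\ell^2(\mathbb Z^d)$, tensored with the second quantization of complex conjugation on $\ell^2(\mathbb Z^d)\otimes L^2(\mathbb R)$. It fixes $\Omega$, commutes with $X$ and $L_{\rm R}$, and sends $\Psi_z(h_u)$ to $\Psi_z(h_{-u})$. It also commutes with $T$, because $\varepsilon$ is even. Hence $\mathcal C\,U(t,0)^*\mathcal C=U(0,-t)$, and
$$
\mathcal CA_x^*\Omega=e^{-itL_{\rm R}}\langle0|U(t,0)|x\rangle\Omega .
$$
Up to a phase and a lattice translation of the fields, the right side is $e^{-itL_{\rm R}}A_{-x}\Omega$. So the spectral measure of $A_x^*\Omega$ is $\mathbb P_t(-x,\cdot)$. ∎

**Lemma 7.2.** There are $\nu_0,B_0>0$ such that, for all $t$ and all real $\nu$ with $|\nu|\le\nu_0$,
$$
\mathbb E_t\big[e^{\nu\cdot x};\,|B|\le B_0\big]\ge\tfrac34\,\mathbb E_t\big[e^{\nu\cdot x}\big].
$$

*Proof.* We first show that $G_t(0,s)\to1$ as $s\to0$, uniformly in $t$. Replacing $U(t+s,s)$ by $U(t+s,0)$ costs at most $\|(U(s,0)-1)(\delta_0\otimes\Omega)\|$, which tends to $0$. Dropping $T$ during $[t,t+s]$ costs at most $s\|T\|$.

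What remains is $\langle0|\mathcal Z_{[0,t]}[e^{-S'}](1)|0\rangle$. Here $S'$ is the part of (2.2) with $u'\in[t,t+s]$, where $n_z(u')=n_z(t)$ and $n'_z(u')=0$. Since $[S']\le Cs$, Lemma 4.1 proves the claim.

By Proposition 6.1 *i* and (7.1), the ratio $G_t(\kappa,s)/G_t(\kappa,0)$ is analytic and uniformly bounded near $\kappa=0$. So it differs from $G_t(0,s)$ by $O(|\kappa|)$.

At $\kappa=-i\nu$, this ratio is the characteristic function of $B$ under the probability measure proportional to $e^{\nu\cdot x}\mathbb P_t$. Its real part is therefore at least $7/8$ for $|\nu|\le\nu_0$ and $0\le s\le s_0$, if $\nu_0$ and $s_0$ are small. The truncation inequality
$$
\operatorname{Prob}\big(|B|>2/s_0\big)\le\frac2{s_0}\int_0^{s_0}\big(1-\mathbb E\cos sB\big)\,ds
$$
gives the lemma with $B_0=2/s_0$. ∎

*Proof of Theorem 3.3.* *i.* Let $u>0$. By Lemma 7.2 with $\nu=0$, followed by Lemma 7.1,
$$
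\mathbb P_t(F\cdot x\le-u)\le\tfrac14+\mathbb E_t\big[e^{-\beta\omega};\ F\cdot x\ge u,\ |B|\le B_0\big]\le\tfrac14+e^{\beta(B_0-u)} .
$$
For large fixed $u$, this is at most $3/8$ for all $t$. If $F\cdot v\le0$, the central limit theorem and $F\cdot DF>0$ would give a lower limit of at least $1/2$. Hence $F\cdot v>0$.

For the upper bound, compare $\langle S_y(t+s)\rangle$ with its value when the reservoir is switched off after time $t$. That value is $e^{-isF\cdot y}\langle S_y(t)\rangle$. The omitted part of (2.2) has mass at most $sC_0$, where $C_0=4\lambda^2\int_0^\infty|c|$. By Lemma 4.1,
$$
\big|\langle S_y(t+s)\rangle-e^{-isF\cdot y}\langle S_y(t)\rangle\big|\le e^{sC_0}-1 .
$$
Letting $t\to\infty$ and then $s\to0$ gives $|F\cdot y|\,|\zeta_y|\le C_0$. Since $v=-i\sum_yy\,\hat\varepsilon(y)\zeta_y$, the upper bound follows.

*ii.* By (7.1), $P_F(\nu)=p(-i\nu)$ exists and is analytic on a ball whose radius is uniform for $|F|\le1$. Lemmas 7.2 and 7.1 give
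$$
\mathbb E_t[e^{\nu\cdot x}]\le\tfrac43\,\mathbb E_t\big[e^{-\nu\cdot x-\beta\omega};\,|B|\le B_0\big]\le\tfrac43\,e^{\beta B_0}\,\mathbb E_t\big[e^{-(\nu+\beta F)\cdot x}\big].
$$
Thus $P_F(\nu)\le P_F(-\nu-\beta F)$ for small $\nu$ and $F$. Exchanging $\nu$ and $-\nu-\beta F$ gives equality.

*iii.* By *ii*, the gradient of $P_F$ vanishes at $\nu=-\beta F/2$. Uniformly for $|F|\le1$,
$$
\nabla P_F(\nu)=v(F)+2D(F)\nu+O(|\nu|^2).
$$
Hence $v(F)=\beta D(F)F+O(|F|^2)$. Since $D$ is continuous at $F=0$, this proves (1.1). ∎
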